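# Framed functions of bounded index form a contractible space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space of framed functions on an $n$-manifold is contractible, by work of Igusa, Lurie and Eliashberg–Mishachev. We prove that the same holds with a bound on the index. If $b>n/2$ or $b=n-1$, the space of framed functions of index $\le b$ on a cobordism $W^n$ is contractible when $(W,\partial_+W)$ is $(n-b-1)$-connected, and is empty otherwise. This gives handle trading in families with any number of parameters. The case $b=n-1$ is the geometric input for the non-compact cobordism hypothesis in every dimension.

## 1. Introduction

A *cobordism* is a compact smooth $n$-manifold $W$ with $\partial W=\partial_-W\cup\partial_vW\cup\partial_+W$, where $\partial_vW=M\times[0,1]$ joins the boundaries of $\partial_\pm W$. Any of these pieces may be empty. A function $f:W\to[0,1]$ is *admissible* if $f^{-1}(0)=\partial_-W$, $f^{-1}(1)=\partial_+W$, $f$ is the projection to $[0,1]$ on $\partial_vW$, and $f$ has no critical points on $\partial W$. Admissible functions form a nonempty convex set.

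A *framed function* has only Morse and birth–death singularities and carries a framing of its negative eigenspaces (see §2). It has *index $\le b$* if its Hessian has at most $b$ non-positive eigenvalues at each critical point. Let $\mathrm{Fr}_b(W)$ be the space of admissible framed functions of index $\le b$. Morse theory shows that $\mathrm{Fr}_b(W)$ is empty unless $(W,\partial_+W)$ is $(n-b-1)$-connected.

### Previous results

*Without an index bound.* Igusa [I1] proved that $\mathrm{Fr}_n(W)$ is $(n-1)$-connected. Contractibility is due to Lurie [L, Thm. 3.4.7] and Eliashberg–Mishachev [EM], with other proofs by Galatius (unpublished) and Kupers [K]. These results give no control of the index.

*With an index bound.* Smale's handle trading was extended to families with few parameters by Cerf [C] and Hatcher–Wagoner [HW]. The strongest general result I know is Hatcher's two-index theorem, in the form proved by Igusa [I2, Ch. VI]. It requires the number of parameters to be bounded in terms of $n$. This restriction is inherited by its applications to positive scalar curvature [W], [HSS, §3].

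*The non-compact cobordism hypothesis.* Lurie [L, §3.4] builds the bordism category through an index filtration $\mathcal F_0\to\dots\to\mathcal F_n$. The fibre of $\mathcal F_b\to\mathrm{Bord}_n$ over a bordism $W$ is $\mathrm{Fr}_b(W)$. To identify $\mathcal F_{n-1}$ with the non-compact bordism category, one needs $\mathrm{Fr}_{n-1}(W)$ to be contractible whenever it is nonempty. Lurie sketches the non-compact cobordism hypothesis for $n=2$ [L, Thm. 4.2.11]; see also [BSZ]. For general $n$ it is formulated, and assumed, by Haïoun [H, §2.3.2].

### New results

Throughout, $\pi:E\to P$ is a smooth bundle of cobordisms with fibre $W$ over a manifold of **arbitrary dimension**. Its structure group preserves $\partial_\pm W$ and the projection $\partial_vW\to[0,1]$. The set $Q\subset P$ is closed, and $P\setminus Q$ is relatively compact. All conditions on functions are fibrewise.

**Theorem A.** *Let $n/2<b\le n$ or $b=n-1$, and let $(W,\partial_+W)$ be $(n-b-1)$-connected. Every admissible framed function of index $\le b$ given over a neighbourhood of $Q$ agrees near $Q$ with one defined on all of $E$.*

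Taking $P=\mathbb R^k$ and $Q=\{|p|\ge1\}$ shows that $\mathrm{Fr}_b(W)$ is weakly contractible. As in [EM], this is understood in terms of smooth families.

**Corollary 1.** *In every dimension, the space of framed functions without critical points of top index is contractible if each component of $W$ meets $\partial_+W$.*

**Corollary 2.** *Under the hypotheses of Theorem A, every $W$-bundle over a closed manifold has a fibrewise framed function of index $\le b$, unique up to homotopy.*

For example, if $n\ge7$ and $(W,\partial_+W)$ is 2-connected, every $W$-bundle has a fibrewise generalized Morse function with all coindices at least 3. Such functions are the input to the family Gromov–Lawson construction. Every bundle of $h$-cobordisms has a framed function of index $\le\lfloor n/2\rfloor+1$.

The global part of the proof concerns functions with arbitrary singularities. Put
$$Z_a(f)=\{\text{critical points of }f\text{ whose Hessian has fewer than }a\text{ negative eigenvalues}\}.$$

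**Theorem B.** *Let $2a<n$ or $a=1$, and let $(W,\partial_-W)$ be $(a-1)$-connected. Let $f$ be admissible on $E$, with no points of $Z_a(f)$ over a neighbourhood of $Q$. Then there is an admissible $f'$, equal to $f$ over a neighbourhood of $Q$, with $Z_a(f')=\emptyset$.*

**Scope.** We prove the geometric statement needed for the non-compact cobordism hypothesis. We do not reprove the categorical part of Lurie's argument. Unlike the two-index theorem, Theorem A bounds the index from one side only. Some restriction on $b$ is necessary, since $\mathrm{Fr}_0(D^n)$ is equivalent to the pseudoisotopy space of $S^{n-1}$.

**Method.** The key idea taken from [EM] is that framed functions extend *leafwise*, with no restriction on the leaves, the parameters or the boundary values. We apply this on submanifolds normal to which the function is already positive definite. This controls the index and reduces Theorem A to Theorem B (§3).

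For Theorem B we cut the bad critical set into small standard pieces, in the spirit of chopping wrinkles [EM97]. We then remove each piece along a disc, by a version of Smale's trick. Using many disjoint discs at once is inspired by the parametrized surgery of [GRW]. The eigenvalue sums and logarithmic potentials below are familiar from $p$-plurisubharmonic function theory [HL].

## 2. Preliminaries

A *family* is a submersion $X\to P$. Differentials, Hessians, metrics and submanifolds are fibrewise. Call a function $\phi\ge0$ *flat* if its Hessian vanishes at each of its zeros. Cut-off functions take values in $[0,1]$ and are always chosen flat.

The set $Z_a(f)$ is closed. We often use two elementary facts.

- If a submanifold $Y$ contains $z\in Z_a(f)$, then $z\in Z_a(f|_Y)$.
- If $z_\nu\in Z_a(f_\nu)$ converge and $\operatorname{Hess}f_\nu(z_\nu)\le H+o(1)$, then $H$ has fewer than $a$ negative eigenvalues.

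**Framings.** Fix a metric, and let $f$ have only Morse and birth–death singularities. Let $C_i$ be the set of critical points with at least $i$ non-positive eigenvalues. A *framing* consists of continuous vertical vector fields $\xi^i$ on $C_i$ with the following properties. At a point with exactly $m$ non-positive eigenvalues, $\xi^1,\dots,\xi^m$ is an orthonormal basis of the non-positive eigenspace. At a birth–death point, $\xi^m$ spans the kernel and the third derivative along it is positive.

**Extension Theorem** [EM, Thm. 1.1.1]. *On a foliated manifold, a leafwise framed function given near a closed set $A$ agrees near $A$ with a leafwise framed function on the whole manifold.*

Let $\Lambda_a(H)$ be the sum of the $n-a+1$ largest eigenvalues of a quadratic form $H$. It is the maximum of the traces of $H$ on $(n-a+1)$-planes, so it is monotone and subadditive. If $\Lambda_a(H)<0$, then $H$ has at least $a$ negative eigenvalues.

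**Lemma 2.1.** *If a compact set $C$ of critical points misses $Z_a(f)$, where $a\ge1$, then $\Lambda_a(\operatorname{Hess}f)<0$ on $C$ for some metric.*

*Proof.* Let $S$ be the Hessian operator for a metric $g$. On $C$ it has at least $a$ eigenvalues $\le-\delta$, for some $\delta>0$. Choose a smooth $\omega>0$ equal to $1$ on $[0,\infty)$ and to a small constant $\kappa$ on $(-\infty,-\delta]$. The metric $g(\omega(S)\cdot,\cdot)$ replaces each eigenvalue $\lambda$ by $\lambda/\omega(\lambda)$. The positive eigenvalues are unchanged, and the $a$-th smallest becomes $\le-\delta/\kappa$. ∎

**Lemma 2.2 (splitting).** *Let $Z$ be a compact set of critical points, each with exactly $j$ negative eigenvalues. In any neighbourhood of $Z$ there is a submanifold $N\supset Z$ of codimension $j$ with a tubular neighbourhood $\Psi(v,u)$, $|u|<2\delta$, in which*
$$f=h(v)-|u|^2,\qquad h=f|_N.$$
*Here $u$ lies in a Euclidean bundle over $N$. The tube can be made uniformly thin by decreasing $\delta$. Moreover:*

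1. *At critical points in $N$, the space $TN$ is the sum of the eigenspaces for the $n-j$ largest eigenvalues.*
2. *If $h'-h$ has compact support and $|h'-h|<\delta^2/2$, there is a function $f'$, the* transfer *of $h'$, that equals $h'-|u|^2$ near $N$ and has $u\cdot\partial_uf'<0$ for $u\ne0$. The difference $f'-f$ is supported in the $\delta$-discs over $\operatorname{supp}(h'-h)$ and is bounded by $\sup|h'-h|$.*

*Proof.* Near $Z$, the $j$ smallest eigenvalues of the Riemannian Hessian are negative and separated from the others. Let $U$ be their spectral bundle and put $N=\{df|_U=0\}$. At a critical point the derivative of this equation is surjective with kernel $U^\perp$. After shrinking, $N$ is therefore a submanifold satisfying (1).

The exponential map of $U|_N$ is a tubular neighbourhood, and $f$ has a nondegenerate maximum at the centre of each of its fibres. Apply the parametrized Morse lemma, and shrink $N$ to a relatively compact subset.

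For (2), take $f'=f+\beta(|u|^2/\delta^2)(h'-h)$, where $\beta=1$ near $0$, $\beta=0$ on $[1,\infty)$, and $|\beta'|\le2$. ∎

## 3. Framing without raising the index

Call $f$ *$c$-convex* if its Hessian has at least $c$ positive eigenvalues at every critical point.

**Lemma 3.1.** *Suppose $f=h+|u|^2$ near $N$. A framing of $h$ for the induced metric determines a framing of $f$. The vectors are unchanged at any point where they already frame the non-positive eigenspace of $f$.*

*Proof.* The Hessian of $f$ is non-positive on the span of $\xi^1,\dots,\xi^m$. So this span projects isomorphically onto the non-positive eigenspace. Project the vectors and apply Gram–Schmidt in the order $\xi^m,\dots,\xi^1$. At a birth–death point this fixes $\xi^m$.

Continuity needs checking only when points with $m-1$ negative eigenvalues converge to a birth–death point with $m$ non-positive ones. At the limit point, projecting and then removing the $\xi^m$-component is the same as projecting to the negative eigenspace. That eigenspace is the limit of the nearby negative eigenspaces. ∎

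**Proposition 3.2.** *Let $X$ be a family of $n$-manifolds without boundary, and let $c\ge0$ and $\epsilon>0$. Let $f$ be framed near a closed set $A$, and $c$-convex on an open neighbourhood $Y$ of a compact set $K$. Then there is a function $f'$ such that:*

- *$f'-f$ has compact support in $Y\setminus A$, and $|f'-f|<\epsilon$;*
- *$f'$ is $c$-convex on $Y$;*
- *$f'$ has a framing near $A\cup K$ that agrees with the given one near $A$.*

*Proof.* Germs along two closed sets glue if they agree near the intersection, so we may assume $Y=X$. If $n=0$ or $c>n$, there is nothing to prove.

*The case $c=0$.* Composing with a function of positive derivative preserves framings. Put $t_i=i\epsilon/2$, $I_i=(t_i-\epsilon/4,t_i+\epsilon/4)$ and $X_i=f^{-1}(t_i)$.

Let $G$ be a framed extension of the germ of $f$ along $A$. Near $X_i$, compose $G$ with an increasing diffeomorphism $\mathbb R\to I_i$ that is the identity near $t_i$. These germs glue with $f$ to a framed germ along $A\cup\bigcup X_i$. Extend it to a framed function $G'$.

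On $f^{-1}[t_i,t_{i+1}]$, compose $G'$ with an increasing diffeomorphism $\mathbb R\to(t_{i-1},t_{i+2})$ that is the identity on $I_i\cup I_{i+1}$. The pieces glue to a framed function $F$, equal to $f$ near $A$, with $|F-f|<\epsilon$. Take $f'=f+\beta(F-f)$, where $\beta$ is a compactly supported cut-off equal to $1$ near $K$.

*The case $1\le c\le n$.* We use induction on $n$ and, for fixed $n$, downward induction on $c$. Let $Z$ be the compact set of critical points in $K$ with exactly $c$ positive eigenvalues. Lemma 2.2, applied to $-f$, gives $f=h+|u|^2$ on a tube around $N\supset Z$.

Choose a closed neighbourhood $A_1$ of $A$ near which $f$ is framed. Make the tube so thin that every disc meeting $A$ has its centre in $A_1$. By Lemma 2.2(1), the framing of $f$ is a framing of $h$ near $A_1\cap N$.

Choose a compact neighbourhood $L$ of $Z$ in $N$. Since $K\cap\partial L$ misses $Z$, the function $h$ is 1-convex near $K\cap\partial L$. We modify $h$ twice, by arbitrarily small amounts.

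1. By the case $(n-c,1)$, make it framed near $K\cap\partial L$, relative to $A_1\cap N$. This creates no critical point without a positive eigenvalue.
2. By the case $(n-c,0)$ with $Y=\operatorname{int}L$, make it framed near the rest of $K\cap L$. We work relative to $A_1\cap N$ and a closed neighbourhood of $K\cap\partial L$.

Let $f_1$ be the transfer of the result. It is $c$-convex and equals $f$ near $A$. By Lemma 3.1 it is framed near $A\cup(K\cap L)$, and hence near some closed neighbourhood $A_2$ of this set.

Every critical point of $f_1$ in $K\setminus L$ has at least $c+1$ positive eigenvalues. Thus $f_1$ is $(c+1)$-convex near $K\setminus\operatorname{int}A_2$. The case $(n,c+1)$, relative to $A_2$, finishes the proof. ∎

**Theorem B implies Theorem A.** Put $c=n-b$. Extend the given function to an admissible $f$ by a partition of unity. Apply Theorem B to $1-f$, with $a=c$ and the two ends exchanged. This makes $f$ $c$-convex.

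Now apply Proposition 3.2 in the fibrewise interior of $E$. Let $A$ consist of a closed collar of the boundary without critical points, together with the part of $E$ over a small closed neighbourhood of $Q$. Let $K$ be the closure of its complement. For small $\epsilon$, the result is admissible, framed and of index $\le b$. ∎

## 4. Proof of Theorem B for $a=1$

We work over the compact set $\overline{P\setminus Q}$. Choose an open set $P_1\supset\pi(Z_1(f))$ with closure in $P\setminus Q$. By Lemma 2.1, choose a metric with $\Delta f<0$ at all critical points not over $P_1$.

Put $F=\log f$. Near $\partial_-E$ we have $\Delta F=\Delta f/f-|\nabla f|^2/f^2<0$. Hence the sets $S_M=\{\Delta F\ge M|\nabla F|\}$, $M>0$, are compact. They decrease with $M$, and their intersection consists of critical points over $P_1$. Fix $M$ such that $S_M$ lies in the interior of $E$ and over $P_1$.

Let $z\in S_M$, and trivialize the bundle near $\pi(z)$. Join $z$ to the interior of $\partial_-W$ by an embedded arc. Using a tube around a slightly longer arc, choose a function $w$ on $W$ such that $w(z)>0$, the set $\{w\ge0\}$ misses $\partial_+W\cup\partial_vW$, and $dw\neq0$ on this set.

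Put $\theta(s)=e^{Cs-1/s}$ for $s>0$ and $\theta(s)=0$ otherwise. Then $\theta''\ge(C-1)\theta'$. For large $C$ it follows that $\Delta\theta(w)>M|\nabla\theta(w)|$ on $\{w>0\}$.

Multiply these functions by cut-offs in $P_1$ and add finitely many. We obtain $\psi\ge0$ with $\Delta\psi\ge M|\nabla\psi|$ everywhere and strict inequality on $S_M$.

For $R>0$ the function $f'=fe^{-R\psi}$ is admissible. At its critical points $\nabla F=R\nabla\psi$, so
$$\Delta\log f'=(\Delta F-M|\nabla F|)-R(\Delta\psi-M|\nabla\psi|).$$
For large $R$ the right side is negative everywhere. Thus $Z_1(f')=\emptyset$. ∎

This completes the proof of Corollary 1.

## 5. Lowering and raising

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Require $\chi'<0$ on $(-1,0)$ and $\chi(s)=e^{1/s}$ for small negative $s$. Then $\chi''\ge|\chi'|$ near $0$.

**Lemma 5.1 (lowering).** *Let $f_\nu=f-(f-g)\chi(\nu\rho)$ and $Y=\{\rho=0\}$. Let $z\in Y$ satisfy $d\rho(z)\ne0$ and $f(z)>g(z)$. If $z$ is a limit of points $z_\nu\in Z_{j+1}(f_\nu)$ with $\nu\to\infty$, then one of the following holds:*

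1. *$z\in Z_{j+1}(f)$;*
2. *$z\in Z_j(f|_Y)$;*
3. *$z\in Z_{j+1}(g|_Y)$, and $dg(z)=-\lambda\,d\rho(z)$ for some $\lambda\ge0$.*

*Proof.* Use $\rho$ as one of the local coordinates. At $z_\nu$,
$$(1-\chi)\,df+\chi\,dg=(f-g)\,\nu\chi'\,d\rho .$$
So $\nu\chi'$ is bounded. After passing to a subsequence, $\chi\to1$ or $\chi\to0$.

If $\chi\to1$, the Hessians of $f_\nu$ along the level sets of $\rho$ converge to that of $g|_Y$. This gives (3).

Suppose $\chi\to0$. Then $z$ is critical for $f|_Y$. The block of $\operatorname{Hess}f_\nu$ along the level sets converges to $\operatorname{Hess}(f|_Y)$. The mixed entries are bounded, and the remaining entry is $O(1)-(f-g)\nu^2\chi''$.

If $\nu^2\chi''$ is unbounded, a negative $j$-plane for $f|_Y$ together with $\partial_\rho$ would be negative for some $f_\nu$. So (2) holds. Otherwise $\nu|\chi'|\le\nu\chi''\to0$. Then $df(z)=0$ and $\operatorname{Hess}f_\nu\le\operatorname{Hess}f(z)+o(1)$, so (1) holds. ∎

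**Lemma 5.2 (raising).** *Let $Y\subset X$ be a closed submanifold of codimension $q\ge a+1$, where $a\ge1$. Let $\phi\ge0$ be flat and compactly supported. Let $O$ be an open set containing $Z_a(f)$ and $Z_a(f+\phi)\cap Y$. Then there is $\theta:X\to[0,1]$, equal to $1$ near $Y\cap\operatorname{supp}\phi$, with $Z_a(f+\theta\phi)\subset O$.*

*Proof.* By Lemma 2.1, choose a metric with $\Lambda_a(\operatorname{Hess}f)<0$ at the critical points in $\operatorname{supp}\phi\setminus O$. Let $r$ be the distance to $Y$.

Choose a nondecreasing smooth $\zeta$ that is $0$ on $[0,1]$, is $e^{-1/(s-1)}$ just to the right of $1$, and is $1$ on $[2,\infty)$. For small $\epsilon>0$ put $r_1=\epsilon^{1/4}$. Define $\theta=\theta_\epsilon(r)$ to vanish for $r\ge2r_1$ and to satisfy
$$\theta'(r)=-\frac\epsilon r\,\zeta(r/r_0)\bigl(1-\zeta(r/r_1)\bigr),$$
with $r_0$ chosen so that $\theta(0)=1$. Then
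$$r|\theta'|\le\epsilon,\qquad \theta''\le|\theta'|/r+O(\sqrt\epsilon).\tag{5.1}$$

We also have the following alternative.

$(*)$ Along a sequence with $\epsilon\to0$ and $|\theta'|/r$ bounded, some subsequence has $\theta\to0$, or has $\theta\to1$ and $\theta''\le0$.

Indeed, if $r\ge\epsilon$, then $\theta\le\epsilon\log(2r_1/\epsilon)\to0$. If $r<\epsilon$, put $s=r/r_0$. Then $\zeta(s)=O(\epsilon)$, so $\limsup s\le1$. Eventually $1-\theta\le\epsilon\log2$ and $\theta''=\epsilon r^{-2}(\zeta-s\zeta')\le0$.

Suppose the lemma fails. Then there are points $z_\epsilon\in Z_a(f+\theta_\epsilon\phi)\setminus O$ with $\epsilon\to0$. They lie in $\operatorname{supp}\phi$, so we may assume they converge to some $z\notin O$. Necessarily $z\in Y$. For small $\epsilon$ we have $z_\epsilon\notin Y$, by the hypothesis on $O$.

Put $\lambda=\phi|\theta'|/r$ at $z_\epsilon$. The Hessian there is
$$\operatorname{Hess}f+\theta\operatorname{Hess}\phi+2\theta'\,d\phi\cdot dr+\phi\theta''dr^2-\lambda\bigl(\operatorname{Hess}(r^2/2)-dr^2\bigr).$$
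The forms $\operatorname{Hess}(r^2/2)$ converge to the form $\Pi$ of orthogonal projection onto the normal space at $z$. We may assume that $dr$ converges to a unit conormal $e$.

If $\lambda\to\infty$ along a subsequence, restrict the Hessian to $(q-1)$-planes in $\ker dr$ converging to the normal part of $\ker e$. The restrictions are eventually negative definite. This contradicts $q-1\ge a$.

So we may assume that $\lambda$ converges and $\theta\to t$. Then $\phi\theta'=-\lambda r\to0$, so $z$ is critical for $f+t\phi$. Since $\phi\ge0$, the standard inequality $|d\phi|^2\le C\phi$ holds. Together with (5.1) it gives $|\theta'd\phi|^2\le C\lambda\epsilon\to0$. There are two cases.

*Suppose $t=0$ or $\phi(z)=0$.* Then $z$ is critical for $f$. By flatness and (5.1), the Hessian is at most
$$\operatorname{Hess}f(z)+\lambda(2e^2-\Pi)+o(1).$$
The nonzero eigenvalues of $2e^2-\Pi$ are $1$, once, and $-1$, with multiplicity $q-1$. Hence $\Lambda_a(2e^2-\Pi)=a+1-q\le0$. So $\Lambda_a$ of the Hessian is eventually negative, a contradiction.

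*Suppose $t>0$ and $\phi(z)>0$.* By $(*)$, we may assume $t=1$ and $\theta''\le0$. The Hessian is then at most $\operatorname{Hess}(f+\phi)(z)+o(1)$. Thus $z\in Z_a(f+\phi)\cap Y\subset O$, again a contradiction. ∎

**Corollary 5.3.** *Let $Y$ have codimension at least $a+1$. Let $\phi_0\ge0$ be a flat function on $Y$ whose support is compact and misses $Z_a(f)$. Then there is $f'$ with $f'|_Y=f|_Y+\phi_0$ and $Z_a(f')=Z_a(f)$. The difference $f'-f$ is supported in an arbitrarily thin tube over $\operatorname{supp}\phi_0$, where $0\le f'-f\le\phi_0$.*

*Proof.* In a tube with normal coordinate $y$, put $\phi=\phi_0e^{-C|y|^2}\beta(y)$. Here $\beta$ is a cut-off equal to $1$ near $0$, so narrow that $\operatorname{supp}\phi$ misses $Z_a(f)$. By Lemma 5.2 with $O=X\setminus\operatorname{supp}\phi$, it suffices to show that $Z_a(f+\phi)$ misses $\operatorname{supp}\phi_0$ for large $C$.

Otherwise, let $z$ be a limit of such points as $C\to\infty$. Along $Y$, the differential is $d(f+\phi_0)$ and the Hessian is $\operatorname{Hess}(f+\phi_0)-2C\phi_0|dy|^2$. If $\phi_0(z)>0$, the Hessian is eventually negative on the normal space. If $\phi_0(z)=0$, flatness gives $z\in Z_a(f)$. Both are contradictions. ∎

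## 6. Moving all minima onto short segments

Let $N$ be a family of $m$-manifolds, $m\ge2$. Write $B(v_0,r)$ for a closed ball in $\mathbb R^m$, and $B(r)=B(0,r)$. A *chart* is a fibre-preserving embedding $\iota:V\times B(1)\to N$, with $V\subset P$ compact. We often identify its source with its image.

**Lemma 6.1.** *In a chart, let $B=B(v_0,R)\subset B(1)$. Suppose $g=A+A'|v-v_0|^2$, with $A'>0$, satisfies $g<H$ on $V\times B$. Let $V'\subset\operatorname{int}V$ be compact and let $0<\sigma<R$. Let $O$ be an open set containing*
$$Z_1(H)\setminus(V'\times\operatorname{int}B)\quad\text{and}\quad\operatorname{int}V\times\operatorname{int}B(v_0,\sigma).$$
*Then there is a cut-off $\theta(p,|v-v_0|)$, supported in $\operatorname{int}V\times B$, with $Z_1((1-\theta)H+\theta g)\subset O$.*

*Proof.* Choose a smooth radius $R(p)\in[\sigma/2,R]$, equal to $R$ on $V'$ and to $\sigma/2$ outside a compact set $V''\subset\operatorname{int}V$. Choose a cut-off $\gamma$, supported in $\operatorname{int}V$ and equal to $1$ near $V''$. Put $\theta=\gamma(p)\chi(\nu\rho)$, where $\rho=|v-v_0|-R(p)$.

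If no $\nu$ works, the offending points accumulate, as $\nu\to\infty$, at a point $(p,v)\notin O$ with $\sigma\le|v-v_0|\le R(p)$. In particular $\gamma=1$ near $p$.

If $\rho<0$ at this point, the new function eventually equals $g$ nearby, and $g$ is regular there. If $\rho=0$, apply Lemma 5.1 with $j=0$. Alternative (1) puts the point in $O$. Alternative (2) is empty. Alternative (3) fails because $g$ increases outwards. ∎

**Proposition 6.2.** *Let $Z_1(h)$ be compact and covered by the interiors of finitely many charts $\iota_\alpha$. Suppose the centres $\iota_\alpha(V_\alpha\times0)$ are pairwise disjoint, and $|h-h_\alpha|<\eta$ on the $\alpha$-th chart for constants $h_\alpha$. Let $\tau>0$. Then there is $h'$ such that $h'-h$ has compact support, $|h'-h|<6\eta$, and*
$$Z_1(h')\subset\bigcup_\alpha\iota_\alpha\bigl(\operatorname{int}V_\alpha\times\{te_1:|t|\le\tau/2\}\bigr).$$

*Proof.* Choose $\sigma<\min(1,\tau/2)$ so that the *cores* $C_\alpha=\iota_\alpha(V_\alpha\times B(\sigma))$ are disjoint. Choose compact sets $V'_\alpha\subset\operatorname{int}V_\alpha$ such that the sets $\Omega_\alpha=\iota_\alpha(\operatorname{int}V'_\alpha\times\operatorname{int}B(1))$ cover $Z_1(h)$.

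*Step 1: into the cores.* Choose pairwise disjoint closed intervals $J_\alpha\subset(h_\alpha-2\eta,h_\alpha-\eta)$. Number the charts so that $J_1>J_2>\cdots$. Let $g_\alpha=A_\alpha+A'_\alpha|v|^2$, with $A'_\alpha>0$, take values in $J_\alpha$ on $B(1)$.

Starting from $h$, apply Lemma 6.1 in each chart in turn, with $B=B(1)$, $g=g_\alpha$ and
$$O=\bigcup_{\beta>\alpha}\Omega_\beta\cup\bigcup_\beta\operatorname{int}C_\beta .$$
Before step $\alpha$, the current function is pointwise a convex combination of $h$ and earlier $g_\beta$. It therefore exceeds $g_\alpha$ on the $\alpha$-th chart, as the lemma requires. The final function $H$ has $|H-h|<3\eta$ and $Z_1(H)\subset\bigcup\operatorname{int}C_\alpha$.

*Step 2: onto the axes.* Work in one core $V\times B(\sigma)$, where $|H-h_\alpha|<4\eta$. The part of $Z_1(H)$ in this core lies in $O=\operatorname{int}V_1\times\operatorname{int}B(\sigma_1)$, for some compact $V_1\subset\operatorname{int}V$ and some $\sigma_1<\sigma$. Put
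$$\phi=\gamma(p)\beta(v)\bigl(h_\alpha+5\eta-\eta|v|^2-H\bigr).$$
Here $\gamma\beta$ is supported in the interior of the core, $\gamma=1$ on a compact neighbourhood $V_2$ of $V_1$, and $\beta=1$ near $0$.

Near $v=0$, the function $H+\phi$ is a convex combination of $H$ and a function with a nondegenerate maximum at $0$. So any point of $Z_1(H+\phi)$ with $v=0$ belongs to $Z_1(H)$. Apply Lemma 5.2 inside the core, with $a=1$ and $Y=\{v=0\}$. We obtain $H'\ge H$ whose $Z_1$-points in the core still lie in $O$, and
$$H'=h_\alpha+5\eta-\eta|v|^2\quad\text{on }V_2\times B(2\kappa)$$
for some $\kappa>0$ with $\sigma_1+2\kappa<\sigma$.

Now apply Lemma 6.1 over $V_2$ with $V'=V_1$, $v_0=\kappa e_1$, $B=B(v_0,\sigma_1+\kappa)$, inner radius $\kappa$, and $g=h_\alpha-5\eta+\eta|v-v_0|^2$. The $Z_1$-points of the result $h'$ in this core lie in $V_2\times\operatorname{int}B(v_0,\kappa)$. There
$$\nabla h'=-2\eta(1-\theta)v+2\eta\theta(v-v_0)+(g-H')\nabla\theta,$$
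and $\nabla\theta$ is parallel to $v-v_0$.

Off the $e_1$-axis, $v$ and $v-v_0$ are independent, so a critical point would have $\theta=1$. But then $\nabla\theta=0$ and $\nabla h'=2\eta(v-v_0)\ne0$. So these $Z_1$-points lie on the axis. Finally $|h'-h_\alpha|\le5\eta$ on the core, which gives $|h'-h|<6\eta$. ∎

## 7. Proof of Theorem B

By §4 and induction, it suffices to treat the following situation:

- $j\ge1$, $2(j+1)<n$, and $(W,\partial_-W)$ is $j$-connected;
- $Z_j(f)=\emptyset$;
- $Z=Z_{j+1}(f)$ is compact and lies over $P\setminus Q$.

We must remove $Z$ by a modification with compact support over $P\setminus Q$.

Lemma 2.2 gives $f=h-|u|^2$ on a tube around $N\supset Z$, with $Z_1(h)=Z$. We take the tube in the interior of $E$ and over $P\setminus Q$. Put $\eta=\delta^2/100$, and make $\delta$ so small that $6\eta<f<1-6\eta$ on the tube.

### 7.1. Choosing disjoint discs

Let $D$ be the unit ball in $\mathbb R^j\times\mathbb R$, with coordinates $x=(u,t)$. A *drain* over a compact set $V\subset P\setminus Q$ consists of the following data.

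- A chart $\iota:V\times B(1)\to N$ over which the tube is trivialized, and a constant $h_0$ with $|h-h_0|<\eta$ on the chart.
- A fibrewise neat embedding $e:V\times D\to E$, with trivial normal bundle, taking $V\times\partial D$ into the interior of $\partial_-E$.

We require that for some $\tau\in(0,1/2]$,
$$e(p,u,t)=\Psi(\iota(p,te_1),2\delta u)\qquad(|u|\le\tfrac12,\ |t|\le\tau),\tag{7.1}$$
$$f(e(p,u,t))<h_0-50\eta\qquad(|u|\ge\tfrac12,\ |t|\le\tau).\tag{7.2}$$
Both conditions persist when $\tau$ decreases.

**Lemma 7.1.** *Given finitely many drains and a point $z\in Z$, there is a drain over a neighbourhood of $p=\pi(z)$ whose chart contains $z$ in its interior and whose discs miss those of the given drains.*

*Proof.* Work first in the fibre over $p$. Project the parts of the given discs that lie in the tube to $N_p$. Their images have measure zero, since $j+1<n-j$. So we can choose a small chart around $z$ whose centre $v$ has its tube fibre disjoint from the given discs.

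Define $e$ on $\{|u|\le\frac12,\ t=0\}$ by (7.1). On the boundary sphere, $f=h(v)-\delta^2<h_0-99\eta$.

Approximate $f_p$ by an admissible Morse function. Since $Z_j(f)=\emptyset$, all its indices are at least $j$. Up to homotopy, its regular sublevel sets are obtained from $\partial_-W$ by attaching cells of dimension at least $j$. Hence the boundary $(j-1)$-sphere deforms into $\partial_-W$ inside $\{f<h_0-50\eta\}$. This extends $e$ over the equatorial disc $\{t=0\}$.

Since $(W,\partial_-W)$ is $j$-connected, $e$ extends over both half-balls, with $\partial D$ mapped into $\partial_-W$. We may arrange that $e$ is smooth, that $\partial D$ avoids the corners, and that (7.1) holds near the central $j$-disc.

Because $2(j+1)<n$, general position makes $e$ a neat embedding disjoint from the given discs, without changing it near the central disc. Then (7.1) and (7.2) hold for small $\tau$.

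Finally, extend $e$ to nearby fibres, keeping (7.1). The remaining conditions hold over a small ball around $p$. ∎

**Lemma 7.2.** *There are finitely many drains with pairwise disjoint images $e_\alpha(V_\alpha\times D)$ such that the interiors of their charts cover $Z$.*

*Proof.* Call a finite set of drains over a common $V$ a *system* if their discs are disjoint and the sets $\iota(V\times\operatorname{int}B(1))$ cover the part of $Z$ over $V$. By Lemma 7.1 and compactness, each $p\in\pi(Z)$ has a neighbourhood carrying a system that avoids any prescribed finite set of drains.

Let $d=\dim P$. Construct finite collections $\mathcal S_0,\dots,\mathcal S_d$ of systems in succession. The interiors of the bases in each $\mathcal S_i$ are to cover $\pi(Z)$, and the discs of $\mathcal S_i$ are to avoid all those of $\mathcal S_0,\dots,\mathcal S_{i-1}$.

The set $\pi(Z)$ has arbitrarily fine finite open covers in $P$ that split into $d+1$ classes, each consisting of sets with disjoint closures. For instance, use slightly enlarged handles of a fine triangulation. Take such a cover so fine that the closure of each set of class $i$ lies in the base of a system of $\mathcal S_i$. Restrict that system to this closure.

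Different systems of the same class now have disjoint bases. Systems of different classes have disjoint discs by construction. ∎

Fix these drains and a common $\tau$. The centres of their charts lie on their discs, so they are disjoint. Apply Proposition 6.2, and let $f_1$ be the transfer of $h'$. Then $f_1$ is admissible, $|f_1-f|<6\eta$, and
$$Z_{j+1}(f_1)\subset\bigcup_\alpha e_\alpha(\operatorname{int}V_\alpha\times I),\qquad I=\{u=0,\ |t|\le\tau/2\}.$$

It remains to remove the part of this set that lies on one drain, by a modification in an arbitrarily small neighbourhood of its discs. We drop the index $\alpha$. The points to be removed lie in $e(V_1\times I)$ for a compact set $V_1\subset\operatorname{int}V$.

### 7.2. Two model functions on the disc

Put $w=f_1\circ e$. It vanishes on $\partial D$, has negative radial derivative there, and takes values in $(0,1)$ inside. By (7.1), (7.2) and Lemma 2.2(2):

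- **(a)** On the box $\{|u|\le\frac12,\ |t|\le\tau\}$ we have $u\cdot\partial_uw<0$ for $u\ne0$. At $u=0$ we have $\partial_uw=0$, $\partial_u^2w<0$ and $w>h_0-7\eta$.
- **(b)** For $|u|\ge\frac12$ and $|t|\le\tau$ we have $w<h_0-44\eta$. In particular $h_0>44\eta$.

Call a function on $D$ a *dome* if its radial derivative is negative away from $0$ and it has a nondegenerate maximum at $0$. Domes form a convex set, and $Z_{j+1}$ of a dome is empty. We construct functions $k\ge w\ge g$.

Fix a smooth convex function $\Theta$ with $\Theta(s)=0$ for $s\le-1$ and $\Theta(s)=s$ for $s\ge1$. Put $\Theta_\mu(s)=\mu\Theta(s/\mu)$. Choose cut-offs $\gamma_1,\gamma_2,\gamma_3$, supported in $\operatorname{int}V$, with $\gamma_3=1$ on $V_1$, $\gamma_2=1$ near $\operatorname{supp}\gamma_3$, and $\gamma_1=1$ near $\operatorname{supp}\gamma_2$.

Choose $0<\mu\le\eta$ with $\max w+4\mu<1$, and put $L=\max w+3\mu$. Let $\beta(t)$ be a cut-off equal to $1$ for $|t|\le\tau/2$ and to $0$ for $|t|\ge\tau$. Set
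$$\ell_p(t)=(1-\gamma_3\beta)(L-\mu t^2)+\gamma_3\beta\,(h_0-20\eta)\ \ge\ h_0-20\eta .$$

Choose $0<\epsilon<1/4$ so small that $\epsilon\sup|\ell'_p|<\eta$, and that on the collar $\{|x|\ge1-\epsilon\}$ we have $w<\eta$ and $w$ has negative radial derivative. Let $\omega$ be smooth and convex, with $\omega=0$ on $[0,1-\epsilon]$ and $\omega(1)=2$. Define
$$k^*=\ell_p(t)-\mu|u|^2-\omega(|x|),\qquad k=w+\Theta_\mu(k^*-w).$$

Then $w\le k<1$, the difference $k-w$ is flat, and $dk$ is a convex combination of $dw$ and $dk^*$. Also $k=w$ near $V\times\partial D$ and, by (a), near $V_1\times I$.

**Claim.** *$Z_j(k)=\emptyset$, and $k$ is a dome wherever $\gamma_3=0$.*

The function $k^*$ is strictly concave in $u$, with $u\cdot\partial_uk^*<0$ for $u\ne0$. We consider three regions.

- *On the box.* By (a), a critical point of $k$ has $u=0$. There $\partial_u^2k$ is a convex combination of two negative definite forms.
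- *Outside the box and the collar.* By (b) and the choice of $L$, we have $k^*>w+\mu$. So $k=k^*$ locally.
- *In the collar.* Either $k=k^*$ locally, or $k^*\le w+\mu<2\eta$. In the second case $\omega>\eta$, so convexity gives $\omega'>\eta/\epsilon>|\ell_p'|$. Then $k^*$ and $w$ both have negative radial derivative, and so does $k$.

This proves the first assertion. If $\gamma_3=0$, then $k^*=L-\mu|x|^2-\omega(|x|)$ is a dome and $k=k^*$ outside the collar. The second assertion follows.

Next choose $\mu'>0$ with $w>5\mu'$ on $\{|x|\le1-\epsilon\}$, and put
$$g=w-\Theta_{\mu'}\bigl(w-\mu'(3-|x|^2)\bigr).$$
Outside the collar, $g=\mu'(3-|x|^2)<w$. In the collar, $g$ has negative radial derivative, and $g=w$ near $\partial D$. So $g\le w$ is a dome, positive in the interior of $D$.

Put $\phi=\gamma_2(k-g)\ge0$. Its support $\Sigma$ is a compact subset of $\operatorname{int}V\times\operatorname{int}D$, and $\phi>0$ on $V_1\times I$. We record two more facts.

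- **(c)** $k-\phi$ is a dome, positive in the interior.
- **(d)** If $\phi(p,x)=0$, then $(p,x)\notin Z_{j+1}(k-s\phi)$ for every $s\in[0,1]$.

If $\gamma_3(p)=0$, all these functions are convex combinations of the domes $k$ and $g$, and both facts follow. Otherwise $\gamma_2(p)=1$, so $k-\phi=g$. At a zero of $\phi$ we then have $k=w=g$, and the point lies in the collar. Since $k\ge w\ge g$, we get $dk=dw=dg\ne0$ there. This proves (c) and (d).

### 7.3. Raising and then lowering the disc

The discs have codimension $n-j-1\ge j+2$. Apply Corollary 5.3 with $a=j+1$ and $\phi_0=\gamma_1(k-w)$. With a sufficiently thin tube, we obtain an admissible $f_2$ such that $Z_{j+1}(f_2)=Z_{j+1}(f_1)$ and $f_2\circ e=k$ near $\Sigma$.

Use tubular coordinates $(p,x,y)$ around the discs. The conclusion of (d) is an open condition on $(p,x)$. So $\Sigma$ is a union of two compact sets: a set $\Sigma_0$ on which that conclusion holds, and a set $\Sigma_1$ on which $\phi>0$.

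Consider the slices
$$x\longmapsto f_2(p,x,y)-s\phi(p,x).$$
By the Claim, (c), (d) and compactness, there is a small $r>0$ such that for all $|y|\le r$:

1. the slices with $s=0$ have no $Z_j$-points in $\Sigma$;
2. the slices with $s=1$ are positive on $\Sigma$ and have no $Z_{j+1}$-points there;
3. the slices with $s\in[0,1]$ have no $Z_{j+1}$-points in $\Sigma_0$.

We also take $r$ so small that $T=\Sigma\times\{|y|\le r\}$ misses the other drains. Define
$$f_3=f_2-\phi(p,x)\,\chi\bigl(\nu(|y|-r)\bigr).$$
This function is admissible by (2), and it equals $f_2$ outside $T$. The set $T$ contains all the points we are removing. So it suffices to show that $Z_{j+1}(f_3)\cap T=\emptyset$ for large $\nu$.

By (3) there are no such points over $\Sigma_0$. Suppose such points accumulate, as $\nu\to\infty$, at a point $z$ over $\Sigma_1$.

If $|y(z)|<r$, then $f_3=f_2-\phi$ near $z$ for large $\nu$. This contradicts (2).

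If $|y(z)|=r$, apply Lemma 5.1 to the pair $f_2>f_2-\phi$, with $Y=\{|y|=r\}$. Its first alternative fails because all points of $Z_{j+1}(f_2)$ in $T$ have $y=0$. The hypersurface $Y$ contains the slice through $z$. So the second alternative contradicts (1), and the third contradicts (2).

Treating each drain in this way gives an admissible function with $Z_{j+1}=\emptyset$. All modifications had compact support over $P\setminus Q$. This completes the induction and proves Theorem B, and hence Theorem A. ∎
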